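\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\diag}{diag}
\newcommand{\gm}{\mathfrak m}
\newcommand{\ga}{\mathfrak a}
\newcommand{\gb}{\mathfrak b}
\newcommand{\gp}{\mathfrak p}
\newcommand{\cn}{\mathcal N}
\newcommand{\St}{\mathcal St}

\begin{document}

\title{Segments and the number of components of Hilbert schemes of points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14C05, 13P10, 13D10}
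\keywords{Hilbert scheme of points, irreducible component, Borel ideal, segment ideal, Gr\"obner stratum, trivial negative tangents}

\begin{abstract}
Combining Gr\"obner strata of Borel ideals with a construction of ideals having trivial negative tangents, we find the exponent that governs the number of irreducible components of the Hilbert scheme of $d$ points in $\mathbb A^n$, for every $n\geq 8$ in characteristic zero. The logarithm of this number lies between constant multiples of $d^{2-2/n}$ and $d^{2-2/n}\log d$. The lower bound is already reached by the components passing through a single segment ideal.
\end{abstract}

\maketitle

\section*{Introduction}

The Hilbert scheme $\Hilb^d(\mathbb A^n)$ is irreducible for $n\leq2$ \cite{Fo}, and reducible for $n\geq3$ and large $d$ \cite{I72}. For fixed $n$ its dimension has been known to be of order $d^{2-2/n}$ since \cite{BI}. Here we study the corresponding problem for the number $\nu_n(d)$ of its irreducible components.

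In \cite{I73} all components are reduced to \emph{elementary} ones, whose points are schemes supported at one point. The first nontrivial example is in \cite{IE}, and the classification is complete for $d\leq10$ \cite{CEVV,GKS}. Infinite families are constructed in \cite{J19,SS}, and 215 further components in \cite{GGGL}. The methods of \cite{J20,FPS} produce components with complicated geometry, but no rate of growth is derived there. To our knowledge, not even an exponential lower bound for $\nu_n(d)$ was available for any fixed $n$.

In \cite{CLMR} Cioffi, Lella, Marinari and Roggero estimate the embedding dimension of a Gr\"obner stratum from the combinatorics of a Borel ideal, and deduce that the revlex segment ideal is a singular point. In section 2 we apply this idea to all Borel ideals at once, with the estimate in the opposite direction, and obtain an upper bound for $\nu_n(d)$ (Proposition \ref{upper}).

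The lower bound takes three steps. In section 3 we exhibit a fixed system of matrix equations with $2^{N^2}$ rigid solutions of size $N$. It rests on the quadratic weights used by Strassen \cite{St} to degenerate matrix multiplication. In section 4 we encode the solutions in graded modules whose size is linear in $N$. In section 5 we place these modules in the top degrees of algebras with trivial negative tangents and of length $O(N^{n/(n-1)})$. The general route, from incidence conditions to truncated modules and then to the Hilbert scheme of points, is that of Vakil \cite{Va}, Erman \cite{Er} and Jelisiejew \cite{J20}. What is new is that no variables are added and the length has the smallest possible order.

In section 6 we prove the main result (Theorem \ref{main}): for $n\geq8$ and large $d$,
\[
\exp\bigl(\gamma_1d^{2-2/n}\bigr)\leq\nu_n(d)\leq\exp\bigl(\gamma_2d^{2-2/n}\log d\bigr),
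\]
and at least $\exp(\gamma_1d^{2-2/n})$ components pass through the singular point of \cite{CLMR}. We do not remove the factor $\log d$, and for $3\leq n\leq7$ we prove only the upper bound.

\section{General setting}

Throughout, $K$ is algebraically closed of characteristic $0$, $n\geq3$ is fixed, $S:=K[z_1,\ldots,z_n]$ and $\gm:=(z_1,\ldots,z_n)$. Constants may depend on $n$. A \emph{term} is a monomial. Term orders refine the degree and satisfy $z_1\prec\cdots\prec z_n$.

For a monomial ideal $J$, let $\cn(J)$ be the set of terms outside $J$. The ideal $J$ is \emph{Borel} if $\cn(J)$ is closed under replacing one factor $z_i$ by a smaller variable. It is the \emph{segment ideal} of colength $d$ if $\cn(J)$ consists of the $d$ smallest terms. For the degree reverse lexicographic order, this is the dehomogenization of the ideal of \cite[Theorem 6.4]{CLMR}.

\begin{remark}\label{adding}
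(1) Every component of $\Hilb^d(\mathbb A^n)$ is stable under $GL_n$. Since $\Hilb^d(\mathbb A^n)$ is dense in $\Hilb^d(\mathbb P^n)$, the latter also has $\nu_n(d)$ components.

(2) Near a disjoint union, the Hilbert scheme is \'etale locally a product. So, if $Z$ is an elementary component of $\Hilb^{d'}(\mathbb A^n)$ with $2\leq d'\leq d$, the unions of a member of $Z$ with $d-d'$ further reduced points are dense in a component $\widetilde Z$ of $\Hilb^d(\mathbb A^n)$. Clearly $\widetilde Z$ determines $d'$ and $Z$.
\end{remark}

A homogeneous ideal $I$ of finite colength has \emph{trivial negative tangents} (TNT) if $\Hom(I,S/I)_{<0}$ is spanned by the derivations $\partial/\partial z_i$. We use the scheme $\Hilb^+$ of \cite{J19}, whose points are the ideals supported at the origin. It has a morphism to the Hilbert scheme of homogeneous ideals, which sends an ideal to its ideal of lowest degree forms.

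\begin{theorem}[{\cite[Theorem 4.5]{J19}}]\label{jel}
If $I$ has TNT, the translation morphism $\Hilb^+\times\mathbb A^n\to\Hilb(\mathbb A^n)$ is an open immersion near $(I,0)$.
\end{theorem}

\begin{corollary}\label{limit}
Let $Z$ be a component containing a homogeneous ideal with TNT. Then $Z$ is elementary, and all the homogeneous ideals with TNT on $Z$ belong to one irreducible family of homogeneous ideals with constant Hilbert function.
\end{corollary}

\begin{proof}
Near each such ideal, translating to the origin and taking lowest degree forms is a morphism that fixes this ideal. These morphisms agree on a dense open subset of $Z$. Take the closure of its image.
\end{proof}

The letter $B$ always denotes a ring $\kappa[[t]]$, where $\kappa\supseteq K$ is a field. A \emph{lifting} of a graded $S$-module $A$ is a finitely generated graded $S\otimes B$-module $A'$, free over $B$ in each degree, with an isomorphism $A'/tA'\cong A\otimes\kappa$.

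\section{Gr\"obner strata and the upper bound}

The Gr\"obner stratum $\St(J)$ of a monomial ideal $J$ parameterizes the ideals with initial ideal $J$. We recall its equations from \cite{LR,CLMR}. To each minimal generator $z^\alpha$ of $J$ attach the polynomial $z^\alpha+\sum c_{\alpha\beta}z^\beta$, where $z^\beta\in\cn(J)$ and $z^\beta\prec z^\alpha$. The coefficients of the remainders of the $S$-polynomials generate the ideal $\mathcal A(J)\subset K[c_{\alpha\beta}]$ of $\St(J)$. The tangent space of $\St(J)$ at $J$ is a subspace of $\Hom(J,S/J)$.

The next estimate uses two-variable slices, as in \cite{RS}.

\begin{lemma}\label{tangent}
If $J$ is Borel of colength $d$, then $\dim\Hom(J,S/J)=O(d^{2-2/n})$.
\end{lemma}

\begin{proof}
Let $\mathcal V$ be the set of terms of $\cn(J)$ in $z_3,\ldots,z_n$, and put $s:=|\mathcal V|$ and $\delta:=d^{1/n}$. At most $(\delta+1)^{n-2}$ terms of $\mathcal V$ have all exponents less than $\delta$. If the exponent of $z_i$ in $v\in\mathcal V$ is at least $\delta$, then $vz_1^az_2^b/z_i^{a+b}\in\cn(J)$ for $a+b\leq\delta$. These are at least $\delta^2/2$ terms, and each of them, together with $i$, determines $v$. Thus $s\leq(\delta+1)^{n-2}+2nd/\delta^2=O(d^{1-2/n})$.

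Put $P:=K[z_1,z_2]$ and write $J=\bigoplus vJ_v$, where $v$ ranges over the terms in $z_3,\ldots,z_n$ and $J_v\subseteq P$ has colength $\ell_v$. The Euler characteristic of $\Ext^\bullet_P(P/J_v,P/J_u)$ is zero, and $\Ext^2_P(P/J_v,P/J_u)$ is dual to $\Hom_P(P/J_u,P/J_v)$. Hence
\[
\dim\Hom_P(J_v,P/J_u)=\ell_u+\dim\Hom_P(P/J_u,P/J_v)\leq\ell_u+\ell_v .
\]
The ideal $J$ is generated by the $vJ_v$ with $v\in\mathcal V\cup z_3\mathcal V\cup\cdots\cup z_n\mathcal V$. Summing over these $v$ and over $u\in\mathcal V$, we get $\dim\Hom(J,S/J)\leq nsd$.
\end{proof}

\begin{proposition}\label{upper}
For $n\geq3$ we have $\log\nu_n(d)=O(d^{2-2/n}\log d)$.
\end{proposition}

\begin{proof}
Use the degree lexicographic order. A component $Z$ meets some stratum $\St(J)$ in a dense subset, so it is the closure of a component of $\St(J)$. Since $Z$ is $GL_n$-stable, $J$ is the generic initial ideal of the ideal of top degree forms of a general member of $Z$. Hence $J$ is Borel \cite[\S15.9]{Ei}. There are at most $d^{nd}$ monomial ideals of colength $d$, so it suffices to bound the number of components of each Borel stratum.

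Put $D:=2d+1$. The $S$-polynomials have degree at most $2d$, and in these degrees the order is given by the weights $w(z_i):=D^n+D^{i-1}$. Give $c_{\alpha\beta}$ the positive weight $w(z^\alpha)-w(z^\beta)$. Then the generators of $\mathcal A(J)$ are homogeneous, of weight at most $2D^{n+1}$.

Choose $e$ of the variables $c_{\alpha\beta}$ that form a basis of the cotangent space at $J$. Modulo $\mathcal A(J)$, every other variable equals a polynomial of the same weight in the chosen ones. After substitution, $\St(J)$ is defined in $\mathbb A^e$ by equations of degree at most $2D^{n+1}$. By the B\'ezout inequality \cite{He} it has at most $(2D^{n+1})^e$ components, and $e=O(d^{2-2/n})$ by Lemma \ref{tangent}.
\end{proof}

\section{Rigid configurations of subspaces}

Let $N\geq2$ and let $v_0,\ldots,v_{N-1}$ be the standard basis of $K^N$. Define $e,f,h$ by
\[
ev_j=j(N-j)v_{j-1},\qquad fv_j=v_{j+1},\qquad hv_j=(N-1-2j)v_j,
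\]
with $v_{-1}=v_N=0$. Let $\pi,\pi'$ be the coordinate projections onto $Kv_0$ and $Kv_{N-1}$, and put
\begin{gather*}
D:=\diag(4^j),\quad G:=\diag(2^{j^2}),\quad\Delta:=\diag(4^{Nj}),\quad\Theta:=\Delta^{-1},\\
\Phi:=(4^{-ij})_{i,j},\quad\sigma:=4^N\cdot1,\quad\tau:=2^{N^2}\cdot1 .
\end{gather*}
These matrices satisfy the following relations, which do not depend on $N$:
\begin{gather}
[h,e]=2e,\quad[h,f]=-2f,\quad[e,f]=h;\label{r1}\\
[h,\pi]=[h,\pi']=\pi f=f\pi'=0,\quad\pi^2=\pi,\quad\pi'^2=\pi';\label{r2}\\
\begin{gathered}
Df=4fD,\quad Gf=2fDG,\quad D\pi=G\pi=\pi,\\
D\Phi f=\Phi(1-\pi'),\quad(1-f)\Phi\pi=\pi;
\end{gathered}\label{r3}\\
[\sigma,e]=[\sigma,f]=[\tau,e]=[\tau,f]=0,\quad\sigma\pi'=4D\pi',\quad\tau\pi'=2DG\pi';\label{r4}\\
\Delta f=\sigma f\Delta,\quad\Delta\pi=\pi,\quad\Delta\Theta=1.\label{r5}
\end{gather}
Set $X\star Y:=GXGYG+\tau\,\Theta GX\Delta GY\Theta G$, and add two matrices $X,Y$ subject to
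\begin{equation}\label{r6}
X\star Y=0,\qquad X\star\Phi+\Phi\star Y=\Phi .
\end{equation}

\begin{lemma}\label{matrices}
The system \eqref{r1}--\eqref{r6} has $2^{N^2}$ solutions in $N\times N$ matrices over $K$ such that:
\begin{itemize}
\item[(i)] no two are simultaneously conjugate over any extension of $K$;
\item[(ii)] a solution over $B$ that reduces to one of them modulo $t$ is conjugate to it.
\end{itemize}
\end{lemma}

\begin{proof}
Keep the matrices above and write $X_{ij}=4^{-ij}x_{ij}$ and $Y_{ij}=4^{-ij}y_{ij}$. Expanding the squares in the exponents, we find
\[
4^{ik}(X\star Y)_{ik}=\sum_{j=0}^{N-1}\Bigl(2^{(i+k-j)^2}+2^{(i+k-j-N)^2}\Bigr)x_{ij}y_{jk}.
\]
The coefficient is odd exactly when $j\equiv i+k\pmod N$. So \eqref{r6} is a system of $2N^2$ equations over $\mathbb Z$ in $2N^2$ unknowns, whose reduction modulo $2$ is
\[
x_{ij}y_{jk}=0,\qquad x_{ij}+y_{jk}=1\qquad(j\equiv i+k \bmod N).
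\]
Each unknown occurs in exactly one of these $N^2$ pairs of equations, and each pair has two solutions, both with nonzero Jacobian. Hensel's lemma gives $2^{N^2}$ solutions over $\mathbb Z_2$ with nonzero Jacobian. They are isolated, hence algebraic over $\mathbb Q$, and we regard them as solutions over $K$.

(i) A matrix commuting with $e$ and $f$ is scalar.

(ii) Since $H^1(\mathfrak{sl}_2,\mathrm{End}(\kappa^N))=0$, after conjugating by a matrix congruent to $1$ we may assume that $e,f,h$ are constant. Then \eqref{r2} determines $\pi$ and $\pi'$. The relations \eqref{r3} determine $D,G,\Phi$ column by column, \eqref{r4} determines the scalars $\sigma,\tau$, and \eqref{r5} determines $\Delta,\Theta$. Finally $X,Y$ are constant because the Jacobian is nonzero.
\end{proof}

\begin{definition}
A \emph{configuration} in a vector space $U$ is a list $\mathcal L=(L_1,\ldots,L_r)$ of subspaces. A \emph{lifting} of $\mathcal L$ is a list of direct summands $L'_i\subseteq U\otimes B$, reducing to $L_i\otimes\kappa$, such that every $L'_i+L'_j$ is a direct summand. We call $\mathcal L$ \emph{rigid} if every lifting is isomorphic to $(L_i\otimes B)_i$.
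\end{definition}

\begin{remark}\label{lattice}
Two nested direct summands of the same rank are equal. It follows that a lifting preserves every relation $L_i\subseteq L_j$, and then every relation $L_i+L_j=L_l$ or $L_i\cap L_j=L_l$.
\end{remark}

The following translation uses von Neumann's coordinatization formulas \cite{vN}.

\begin{proposition}\label{configurations}
There is an integer $r$ such that, for every $N\geq2$, there are $2^{N^2}$ rigid configurations of $r$ subspaces in $K^{3N}$, pairwise non-isomorphic over every extension of $K$.
\end{proposition}

\begin{proof}
Introduce names for $0$, $1$ and all intermediate results in \eqref{r1}--\eqref{r6}. The system becomes a fixed finite list of relations $Z_1=1$, $Z_aZ_b=Z_c$, $Z_a+Z_b=Z_c$ among matrices $Z_a$.

Write $U=U_1\oplus U_2\oplus U_3$ with $U_i=K^N$. For $i<j$, let $\Gamma_{ij}(Z)\subseteq U_i\oplus U_j$ be the graph of $-Z\colon U_i\to U_j$. Over any ring of scalars,
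\begin{align*}
\Gamma_{13}(Z'Z)&=\bigl(\Gamma_{12}(Z)+\Gamma_{23}(Z')\bigr)\cap(U_1+U_3),\\
\Gamma_{12}(Z+Z')&=\Bigl(\bigl[(\Gamma_{12}(Z)+U_3)\cap(\Gamma_{13}(Z')+U_2)\bigr]+\Gamma_{23}(1)\Bigr)\cap(U_1+U_2).
\end{align*}
To a solution attach the list of the $U_i$, the $U_i+U_j$, the $\Gamma_{ij}(Z_a)$, and all subspaces occurring in these formulas for $(Z,Z')=(Z_a,Z_b)$. Its length does not depend on $N$. An isomorphism of two such lists is block diagonal with equal blocks, so it conjugates the solutions.

In a lifting we have $U\otimes B=U'_1\oplus U'_2\oplus U'_3$. By Remark \ref{lattice}, the lifting of $\Gamma_{ij}(Z_a)$ is the graph of a map $-Z_a^{ij}\colon U'_i\to U'_j$. Identify the $U'_i$ with $B^N$, compatibly with reduction, so that $Z_1^{12}=Z_1^{23}=1$. The first formula, with $Z$ or $Z'$ equal to $1$, gives $Z_a^{12}=Z_a^{13}=Z_a^{23}$. By both formulas these matrices solve the system over $B$, and they determine the whole lifting. Now apply Lemma \ref{matrices}.
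\end{proof}

\section{Modules supported on linear spaces}

From now on $n\geq8$, and $r$ is as in Proposition \ref{configurations}. Fix $r$ general $3$-planes $\Pi_i$ in a $\mathbb P^6\subset\mathbb P^{n-1}$. Any two meet in a single point $o_{ij}$, and no three meet. Let $\gp_i\subset S$ be the ideal of $\Pi_i$. For a configuration $\mathcal L$ in $U$, put
\[
F:=S\otimes U,\qquad T_i:=(S/\gp_i)\otimes(U/L_i),\qquad T:=\textstyle\bigoplus_iT_i .
\]
Let $E$, $Q$ and $C$ be the kernel, image and cokernel of the natural map $F\to T$.

\begin{lemma}\label{regularity}
The sheaf of $C$ is $\bigoplus_{i<j}\mathcal O_{o_{ij}}\otimes U/(L_i+L_j)$. There is a constant $c_0$, independent of $U$ and $\mathcal L$, such that the generators, relations and second syzygies of $E$ have degree at most $c_0$.
\end{lemma}

\begin{proof}
Choose $m_0$ so that, in every degree $m\geq m_0$:
\begin{itemize}
\item[(1)] there are forms $f_{ij}$ that are nonzero at $o_{ij}$ and vanish on $\Pi_l$ for $l\neq i,j$;
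\item[(2)] every form on $\Pi_i$ vanishing at all the $o_{ij}$ is the restriction of a form in $\bigcap_{j\neq i}\gp_j$.
\end{itemize}
Condition (2) holds for large $m$ because each $\Pi_i\cap\Pi_j$ is a reduced point. Taking differences at the points $o_{ij}$ gives a map
\[
T\longrightarrow\textstyle\bigoplus_{i<j}S/(\gp_i+\gp_j)\otimes U/(L_i+L_j)
\]
that kills $Q$. By (1) it is surjective in degree $m$.

For an element of its kernel, the two values at $o_{ij}$ come from one vector $u_{ij}\in U$. After subtracting the images of suitable multiples of the $f_{ij}\otimes u_{ij}$, all these values vanish, and by (2) the remainder lies in $Q$. This identifies $C_{\geq m_0}$ and gives $\reg C\leq m_0$. Hence $\reg E\leq m_0+2$, and we take $c_0:=m_0+4$.
\end{proof}

The constant $c_0$ is unchanged if we move all the $\Pi_i$ by one element of $GL_n$. We set $\overline E(\mathcal L):=E/E_{>c_0}$.

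\begin{proposition}\label{few}
Consider rigid configurations in $U$ that are pairwise non-isomorphic over every extension of $K$. If all their modules $\overline E(\mathcal L)$ occur in a flat family of graded modules over one irreducible variety, then there are at most $r^{r\dim U}$ of them.
\end{proposition}

\begin{proof}
Fix one configuration $\mathcal L$. Choose a map from some $\operatorname{Spec}B$ to the base, sending the closed point to the point of $\overline E(\mathcal L)$ and the generic point to the generic point. This gives a lifting $\overline E'$ of $\overline E(\mathcal L)$.

\emph{Step 1: lifting $E$ and $Q$.} Let $G_2\to G_1\to G_0\to E$ be the beginning of the minimal resolution. The $G_i$ are generated in degrees at most $c_0$. So we can successively lift the maps to a complex $G_2\otimes B\to G_1\otimes B\to G_0\otimes B$ that presents $\overline E'$ in these degrees. All the relations lift, so its cokernel $E'$ is a lifting of $E$. Being presented in degrees at most $c_0$, the module $E'$ is determined by $\overline E'$, compatibly with base change.

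The support of $Q$ has codimension at least $4$, so $\Ext^1(E,S)=\Ext^2(Q,S)=0$. Therefore $E\subseteq F$ lifts to an inclusion $E'\subseteq F\otimes B$, whose cokernel $Q'$ is a lifting of $Q$.

\emph{Step 2: lifting $T_i$.} The annihilators of $C$ and of $T_j$, for $j\neq i$, have height at least $3$ in $S/\gp_i$. So $\Ext^l(C,T_i)=\Ext^l(T_j,T_i)=0$ for $l\leq2$. Consequently
\[
\Ext^l(T_i,T_i)\longrightarrow\Ext^l(Q,T_i)
\]
is surjective for $l=1$ and injective for $l=2$.

We construct a lifting $T'_i$ and a lifting $Q'\to T'_i$ of $Q\to T_i$, order by order in $t$, by the stability argument of \cite{Ho}. The obstructions to extending the two modules to the next order have the same image in $\Ext^2(Q,T_i)_0$. The one for $Q'$ vanishes, so the one for $T'_i$ does too. The obstruction to extending the map then lies in $\Ext^1(Q,T_i)_0$, and we remove it by changing the extension of $T'_i$ by an element of $\Ext^1(T_i,T_i)_0$. Passing to the limit in each degree, we get an inclusion $Q'\subseteq\bigoplus T'_i$ whose cokernel $C'$ is a lifting of $C$.

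\emph{Step 3: lifting $\mathcal L$.} The map $U\otimes B\to(T'_i)_0$ is surjective, so its kernel $L'_i$ is a direct summand lifting $L_i$. The sheaf of $C'$ has support finite over $B$. Since $B$ is complete, this sheaf is a direct sum of sheaves $\mathcal C_{ij}$, where $\mathcal C_{ij}$ specializes to the summand at $o_{ij}$. The $B$-module $H^0(\mathcal C_{ij})$ is free of rank $\dim U/(L_i+L_j)$.

For $l\neq i,j$, the sheaf of $T'_l$ and $\mathcal C_{ij}$ have disjoint supports, as can be checked on the closed fibre. Since $U\otimes B$ maps to zero in $C'$, the two maps $U\otimes B\to H^0(\mathcal C_{ij})$ through $T'_i$ and through $T'_j$ are therefore opposite. They are surjective and kill $L'_i+L'_j$. So $(U\otimes B)/(L'_i+L'_j)$ has a free quotient whose rank is its minimal number of generators, and hence it is free. Thus $(L'_i)$ is a lifting of $\mathcal L$, and by rigidity it is isomorphic to $(L_i\otimes B)$.

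\emph{Step 4: counting.} Embed the rings $B$ chosen for the various configurations in one algebraically closed field $\Omega$, compatibly with the function field of the base. By Step 1, the module $E'_\Omega$ does not depend on $\mathcal L$ up to isomorphism. Neither does the map $F_\Omega\to Q'_\Omega$: indeed $\dim Q'_\Omega\leq4$, so $F_\Omega$ is the double dual of $E'_\Omega$.

The module $Q'_\Omega$ has at most $\sum\dim U/L_i\leq r\dim U$ associated primes of dimension $4$, by its multiplicity. Each $(T'_i)_\Omega$ is zero or Cohen--Macaulay of dimension $4$, by semicontinuity. No two of them share an associated prime, because their projective supports meet in dimension at most $0$. Moreover $\dim C'_\Omega\leq1$. Hence these primes are partitioned into the sets $\mathcal P_i:=\operatorname{Ass}(T'_i)_\Omega$, and
\[
L'_i\otimes\Omega=\ker\Bigl(U\otimes\Omega\longrightarrow\textstyle\bigoplus_{\mathfrak q\in\mathcal P_i}(Q'_\Omega)_{\mathfrak q}\Bigr).
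\]
By Step 3, the partition determines $\mathcal L\otimes\Omega$ up to isomorphism. There are at most $r^{r\dim U}$ partitions.
\end{proof}

\section{Ideals with trivial negative tangents}

Put $p:=\lfloor n/2\rfloor$ and $q:=\lceil n/2\rceil$, so that $p,q\geq4$. Rename the variables $x_1,\ldots,x_p,y_1,\ldots,y_q$, and let $S_{a,b}$ be the space of forms of bidegree $(a,b)$. A term is \emph{pure} if $a=0$ or $b=0$, and \emph{mixed} otherwise. Set
\[
M:=pq+1,\qquad c:=c_0+nM,\qquad\mu:=20(c+1),
\]
and let $k$ be a sufficiently large power of $M$. The symbol $o(1)$ refers to $k\to\infty$.

Consider the terms of degree $k+c$ in which every exponent, except that of $y_q$, is a multiple of $\mu$ in $[k/2n,k/n]$. Choose $3N$ of them, where
\begin{equation}\label{N}
N:=\Bigl\lfloor\tfrac13\bigl(k/(4n\mu)\bigr)^{n-1}\Bigr\rfloor,
\end{equation}
and call them \emph{sites}. A term of degree at least $k-1$ divides at most one site. A divisor of degree at least $k$ of a site involves all the variables and has bidegree $(a,b)$ with $a,b\geq k/n$. Its exponents of $x_1$ and $y_1$ are congruent to one of $0,-1,\ldots,-c$ modulo $\mu$.

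Let $\ga$ be the ideal spanned by the terms of degree at least $k$ that divide no site.

\begin{remark}\label{sites}
(1) If a term $m\in\ga$ of degree greater than $k$ involves some $x_i$, then $m/x_j\in\ga$ for some $j$. Otherwise $m$ involves all the variables, $m/x_1$ and $m/x_2$ divide the same site, and so does $m$. The same holds for the $y_i$.

(2) Index a basis $(u_s)$ of $U:=K^{3N}$ by the sites. Send the term $s/m$, where $\deg m\leq c$, to the functional dual to the basis element $m\otimes u_s$ of $F$. This identifies the module $\gm^k/\ga$ with the $K$-dual of $F/F_{>c}$, with degree $k+c-j$ corresponding to $F_j^*$.
\end{remark}

The \emph{colour} of a term $y^\beta$ is $\sum j\beta_j$ modulo $q$. Among the multiples $y_1m,\ldots,y_qm$ of a term $m$ in the $y_j$, each colour occurs exactly once. Let $V\subset S_{0,k-1}$ be spanned by the terms of colour different from $1$. By the previous observation, its codimension $\eta$ is $(1/q+o(1))\dim S_{0,k-1}$. Since $q$ divides $k-1$, the powers $y_j^{k-1}$ lie in $V$. Any other term of degree $k$ than a power $y_j^k$ has two divisors of degree $k-1$ and different colours, so $S_{0,1}V=S_{0,k}$.

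Let $W_{0,k}\subset S_{0,k}$ and $W_{k,0}\subset S_{k,0}$ be spanned by the terms that are $M$-th powers.

\begin{lemma}\label{boundary}
Let $\varphi\colon V\to S_{0,k-1}$ be linear. If $\sum y_j\varphi(w_j)\in W_{0,k}$ whenever $\sum y_jw_j=0$, then $\varphi$ is multiplication by a scalar.
\end{lemma}

\begin{proof}
The condition is $\mathbb Z^q$-graded. So we may assume $\varphi(m)=\lambda_mmy^\alpha$ on terms, where $\alpha\in\mathbb Z^q$ has sum zero and $\lambda_m=0$ if $my^\alpha$ is not a term.

Let $u$ be a term of degree $k-2$. If $j\neq l$ and $y_ju,y_lu\in V$, the Koszul relation gives $\lambda_{y_ju}=\lambda_{y_lu}$, unless $y_jy_luy^\alpha$ is an $M$-th power. This exception occurs for at most one pair $\{j,l\}$. Since $u$ has $q-1\geq3$ multiples $y_ju$ in $V$, they all have the same coefficient, which we call $\lambda(u)$.

Let $v$ be a term of degree $k-3$. We have $\lambda(y_jv)=\lambda(y_lv)$ if $y_jy_lv\in V$, and for each $j$ this holds for all $l$ but one. The complete graph on $q$ vertices stays connected when a matching is removed, so $\lambda(y_jv)$ does not depend on $j$. Hence $\lambda$ is constant. If $\alpha\neq0$, choose $l$ with $\alpha_l<0$. The coefficient of $y_j^{k-1}$ vanishes for $j\neq l$, so $\varphi=0$.
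\end{proof}

\begin{proposition}\label{bulk}
There is a bigraded subspace $W\subset S_k$, with pure parts $W_{0,k}$ and $W_{k,0}$, such that $W$ and $W^\circ:=W\cap\ga_k$ have the following properties, as well as those obtained by exchanging $x$ and $y$:
\begin{itemize}
\item[(a)] $W+\ga_k=S_k$;
\item[(b)] if $g\in S_{k-1}$ and $S_{0,1}g\subseteq W$, then $g=0$;
\item[(c)] $S_{1,0}W^\circ_{a,b}=\ga_{a+1,b}$ whenever $a,b\geq1$ and $a+b=k$;
\item[(d)] if $\varphi\colon W_{1,k-1}\to S_{0,k-1}$ is linear and $\sum y_j\varphi(w_j)\in W$ whenever $\sum y_jw_j=0$, then $\varphi$ is a linear combination of the $\partial/\partial x_i$.
\end{itemize}
\end{proposition}

\begin{proof}
For $a,b\geq2$, take $W_{a,b}$ general of codimension $\lceil\frac14\dim S_{a,b}\rceil$. Take $W_{1,k-1}$ general of codimension $p\eta$, and define $W_{k-1,1}$ symmetrically. All these codimensions are at most $(\frac14+o(1))\dim S_{a,b}$.

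The properties can be checked on each $W_{a,b}$ separately. Conditions (a) and (b) are open, and (c) is open among the subspaces satisfying (a). Condition (d) is open among the subspaces with $S_{0,1}W_{1,k-1}=S_{1,k}$: there the relations form a vector bundle, and the $p$ derivations are independent solutions. Grassmannians are irreducible, so one example for each condition suffices. Note that (b) passes to smaller subspaces, while (a) and (c) pass to larger ones.

For (d), take $S_{1,0}V=\bigoplus x_iV$ and apply Lemma \ref{boundary} to each summand.

For (b), the span of the terms whose $y$-part avoids a given colour has the required property. Avoid a least frequent colour if $a,b\geq2$, and the colour $1$ if $a=1$. The space $W_{0,k}$ also has the property, because a term has at most one multiple by a variable that is an $M$-th power. For $b=1$ we check the symmetric statement, concerning $S_{1,0}g\subseteq W_{1,k-1}$. Since $p^2>q$, we have $p\cdot p\eta\geq\dim S_{0,k-1}$. So there are linear maps $\psi_1,\ldots,\psi_p\colon S_{0,k-1}\to K^{p\eta}$ with no common kernel, and we take the kernel of $\sum x_ig_i\mapsto\sum\psi_i(g_i)$.

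For (a) and (c), write $S_{0,b}=A'\oplus A''$ as follows. If $S_{a,b}$ contains no divisor of a site, $A'=0$. Otherwise $b\geq k/n$, and $A'$ is spanned by the terms whose exponent of $y_1$ is congruent to one of $0,\ldots,-c$ modulo $\mu$. The other terms span $A''$. Then $S_{a,0}A''\subseteq\ga$ and $\dim A''\geq\frac9{10}\dim S_{0,b}$. We claim that there is a subspace $V''\subseteq S_{a,0}A''$ with
\[
S_{1,0}V''=S_{a+1,0}A'',\qquad\operatorname{codim}V''\geq\bigl(\tfrac38-o(1)\bigr)\dim(S_{a,0}A'').
\]
Granting this, $S_{a,0}A'\oplus V''$ satisfies (a), and it satisfies (c) by Remark \ref{sites}(1). Its codimension exceeds the prescribed one, since $\frac9{10}\cdot\frac38>\frac14$.

If $a\geq k/2$, multiply $A''$ by the span of $x_1^a$ and of the terms in $S_{a,0}$ with even exponent of $x_1$. This span generates $S_{a+1,0}$ and has relative codimension $\frac12-o(1)$.

If $a<k/2$, then $\dim A''\to\infty$. Split a basis of $A''$ into blocks of $p$ elements, and put in $V''$ all the multiples of the fewer than $p$ elements left over. For each block, take the space of gradients $\nabla S_{a+1,0}\subset(S_{a,0})^p$. Its relative codimension is
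\[
1-\frac{a+p}{p(a+1)}\geq\frac{p-1}{2p}\geq\frac38 .
\]
By Euler's formula, $S_{1,0}\cdot\nabla S_{a+1,0}$ contains $\nabla S_{a+2,0}$. So it contains $\nabla(x_jg)-x_j\nabla g$ for $g\in S_{a+1,0}$, which is $g$ times the $j$-th unit vector. This proves the claim.
\end{proof}

Fix such a $W$. For a space $\Lambda$ of $n-4\geq p$ linear forms, consider the condition
\begin{equation}\label{colon}
g\in S_{k-1},\ \Lambda g\subseteq W\ \Longrightarrow\ g=0 .
\end{equation}
It is open, and by (b) it holds if $\Lambda\supseteq S_{1,0}$. After moving the $\Pi_i$ by a general element of $GL_n$, we may assume that it holds for every $\Lambda=(\gp_i)_1$.

Let $\mathcal L$ be a configuration of $r$ subspaces in $U$. Using Remark \ref{sites}(2), let $\gb$ be the ideal with $\ga\subseteq\gb\subseteq\gm^k$ such that $\gb/\ga$ is the dual of $Q/Q_{>c}$. Define $I_{\mathcal L}$ to be the ideal generated by $W\cap\gb_k$.

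\begin{theorem}\label{tnt}
The ideal $I:=I_{\mathcal L}$ contains $\gm^{k+c+1}$ and has TNT. Up to a fixed shift of degrees, the dual of $(S/I)_{\geq k+nM}$ is $\overline E(\mathcal L)$.
\end{theorem}

\begin{proof}
We have $W^\circ\subseteq I_k\subseteq W$. By (c) and its symmetric version,
\begin{equation}\label{mixed}
S_1W^\circ\ \text{contains every mixed term of }\ga_{k+1}.
\end{equation}
Let $m\in\ga$ be a term of degree at least $k+nM$. If $m$ is pure, it is divisible by a term of $W_{0,k}$ or $W_{k,0}$. If $m$ is mixed, it has a divisor in $\ga_{k+1}$ by Remark \ref{sites}(1). When this divisor is pure, we replace one of its factors by a factor of $m$ of the other kind. The result is mixed and is still in $\ga$, since one of its two degrees is $1$. In every case $m\in I$.

As $Q\subseteq T$ has no socle, $\gb/\ga$ is generated in degree $k$. Hence (a) gives $I+\ga=\gb$. So $I$ and $\gb$ agree in degrees at least $k+nM$, which proves everything except TNT.

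\emph{Degree $-1$, on $W^\circ$.} An element of $\Hom(I,S/I)_{-1}$ restricts to a linear map $\varphi\colon W^\circ\to S_{k-1}$ such that
\[
\textstyle\sum z_i\varphi(w_i)\in W\quad\text{whenever }w_i\in W^\circ\text{ and }\sum z_iw_i=0 .
\]
The maps with this property form a bigraded space, which contains the $\partial/\partial z_i$. We show that they span it. Let $\varphi$ have bidegree $(\delta,-1-\delta)$; by symmetry we may assume $\delta\leq-1$. Then $\varphi$ vanishes on $W_{0,k}$. It also vanishes on $W^\circ_{1,k-1}=W_{1,k-1}$, for degree reasons if $\delta\leq-2$, and after subtracting a combination of the $\partial/\partial x_i$ if $\delta=-1$, by (d).

Now let $a\geq2$, and suppose that $\varphi$ vanishes on $W^\circ_{a-1,k-a+1}$. For $w\in W^\circ_{a,k-a}$ and any $j$, (c) gives $y_jw=\sum x_iw_i$ with $w_i\in W^\circ_{a-1,k-a+1}$. Hence $y_j\varphi(w)\in W$ for all $j$, and $\varphi(w)=0$ by (b). By induction, $\varphi=0$.

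\emph{Degree $-1$, on $I_k$.} We may now assume that $\varphi\in\Hom(I,S/I)_{-1}$ vanishes on $W^\circ$. The quotient $I_k/W^\circ\cong Q_c^*$ is spanned by the images of the $(T_i)_c^*$. Let $w\in I_k$ represent an element of the $i$-th image. The pure components of $w$ lie in $W^\circ$, so we may discard them. For $\ell\in(\gp_i)_1$, the form $\ell w$ is then a combination of mixed terms of $\ga_{k+1}$. By \eqref{mixed} we have $\varphi(\ell w)=0$, so $\ell\varphi(w)\in I_k\subseteq W$. Now \eqref{colon} gives $\varphi(w)=0$. Since $I_k$ generates $I$, we get $\varphi=0$.

\emph{Lower degrees.} If $\varphi$ has degree $-2$, each $z_i\varphi$ is a derivation $D_i$ with constant coefficients. The derivations $z_jD_i-z_iD_j$ of $S$ kill $I_k$, which contains $n$ algebraically independent forms. So they vanish, which forces $D_i=0$ and $\varphi=0$. If $\varphi$ has degree less than $-2$, then $z_i\varphi=0$ by induction, and again $\varphi=0$.
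\end{proof}

\section{Components through the segment point}

\begin{theorem}\label{main}
For every $n\geq8$ there are constants $\gamma_1,\gamma_2>0$ such that, for all large $d$,
\[
\exp\bigl(\gamma_1d^{2-2/n}\bigr)\leq\nu_n(d)\leq\exp\bigl(\gamma_2d^{2-2/n}\log d\bigr).
\]
Moreover, for every term order refining the degree, the segment ideal of colength $d$ lies on at least $\exp(\gamma_1d^{2-2/n})$ irreducible components of $\Hilb^d(\mathbb A^n)$.
\end{theorem}

\begin{proof}
The upper bound is Proposition \ref{upper}. Let $k$ be the largest power of $M$ with $\binom{k+c+n}{n}\leq d$. By \eqref{N}, the integer $N$ is at least a positive constant times $d^{1-1/n}$.

Take the $2^{N^2}$ configurations $\mathcal L$ of Proposition \ref{configurations}. By Theorem \ref{tnt}, the ideals $I_{\mathcal L}$ have TNT and colength at most $d$. Let $Z$ be a component of some $\Hilb^{d'}(\mathbb A^n)$ containing one of them. By Corollary \ref{limit}, $Z$ is elementary, and all the $I_{\mathcal L}$ on $Z$ belong to one irreducible family of homogeneous ideals $I$ with constant Hilbert function. The duals of the modules $(S/I)_{\geq k+nM}$ form a flat family containing the corresponding $\overline E(\mathcal L)$. By Proposition \ref{few}, $I_{\mathcal L}$ lies on $Z$ for at most $r^{3rN}$ of the configurations.

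Therefore the number of such components $Z$ is at least
\[
2^{N^2}r^{-3rN}\geq\exp\bigl(\gamma_1d^{2-2/n}\bigr)
\]
for a suitable $\gamma_1>0$ and all large $d$. By Remark \ref{adding}(2), they give distinct components $\widetilde Z$ of $\Hilb^d(\mathbb A^n)$.

It remains to show that the segment ideal $J$ lies on every $\widetilde Z$. Let $I_{\mathcal L}\in Z$ have colength $d'$. The set $\cn(J)$ contains all the terms of degree at most $k+c$, so its span surjects onto $S/I_{\mathcal L}$, with a kernel of dimension $d-d'$. Choose $d-d'$ points successively, so that vanishing at each one cuts down the remaining kernel. We obtain an ideal $I'\in\widetilde Z$ such that $\cn(J)$ is a basis of $S/I'$. As $\cn(J)$ consists of the smallest terms, $J$ is the initial ideal of $I'$. So $J$ is in the closure of the $GL_n$-orbit of $I'$, and $J\in\widetilde Z$.
\end{proof}

\begin{corollary}
For every $n\geq8$,
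\[
\lim_{d\to\infty}\frac{\log\log\nu_n(d)}{\log d}=2-\frac2n .
\]
The same limit holds for the total number of elementary components of length at most $d$.
\end{corollary}

\begin{proof}
The first statement follows from Theorem \ref{main}. For the second, the components $Z$ counted in its proof are elementary, and by Remark \ref{adding}(2) the total number is at most $\nu_n(d)+1$.
\end{proof}

\begin{remark}
There are at most $d^{nd}$ monomial ideals of colength $d$. So for $n\geq8$ and large $d$ the components far outnumber the torus fixed points of the Hilbert scheme. The hypothesis $n\geq8$ enters in section 5, which needs two groups of at least four variables; section 4 needs only $n\geq7$. We do not know whether the exponent is $2-2/n$ for $3\leq n\leq7$ as well.
\end{remark}

\begin{thebibliography}{99}
\bibitem{BI} J. Brian\c con and A. Iarrobino, \emph{Dimension of the punctual Hilbert scheme}, J. Algebra 55 (1978), 536--544.
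\bibitem{CEVV} D. Cartwright, D. Erman, M. Velasco and B. Viray, \emph{Hilbert schemes of 8 points}, Algebra Number Theory 3 (2009), 763--795.
\bibitem{CLMR} F. Cioffi, P. Lella, M. G. Marinari and M. Roggero, \emph{Segments and Hilbert schemes of points}, Discrete Math. 311 (2011), 2238--2252.
\bibitem{Ei} D. Eisenbud, \emph{Commutative algebra with a view toward algebraic geometry}, Springer, 1995.
\bibitem{Er} D. Erman, \emph{Murphy's law for Hilbert function strata in the Hilbert scheme of points}, Math. Res. Lett. 19 (2012), 1277--1281.
\bibitem{FPS} G. Farkas, R. Pandharipande and A. Sammartano, \emph{Irrational components of the Hilbert scheme of points}, arXiv:2405.11997.
\bibitem{Fo} J. Fogarty, \emph{Algebraic families on an algebraic surface}, Amer. J. Math. 90 (1968), 511--521.
\bibitem{GKS} M. Ga\l\k azka, H. Keneshlou and K. \v Sivic, \emph{Components of Hilbert schemes of low degree and smoothable algebras}, arXiv:2512.09428.
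\bibitem{GGGL} F. Giovenzana, L. Giovenzana, M. Graffeo and P. Lella, \emph{New components of Hilbert schemes of points and 2-step ideals}, arXiv:2507.02789.
\bibitem{He} J. Heintz, \emph{Definability and fast quantifier elimination in algebraically closed fields}, Theoret. Comput. Sci. 24 (1983), 239--277.
\bibitem{Ho} E. Horikawa, \emph{On deformations of holomorphic maps III}, Math. Ann. 222 (1976), 275--282.
\bibitem{I72} A. Iarrobino, \emph{Reducibility of the families of 0-dimensional schemes on a variety}, Invent. Math. 15 (1972), 72--77.
\bibitem{I73} A. Iarrobino, \emph{The number of generic singularities}, Rice Univ. Studies 59 (1973), 49--51.
\bibitem{IE} A. Iarrobino and J. Emsalem, \emph{Some zero-dimensional generic singularities; finite algebras having small tangent space}, Compositio Math. 36 (1978), 145--188.
\bibitem{J19} J. Jelisiejew, \emph{Elementary components of Hilbert schemes of points}, J. Lond. Math. Soc. 100 (2019), 249--272.
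\bibitem{J20} J. Jelisiejew, \emph{Pathologies on the Hilbert scheme of points}, Invent. Math. 220 (2020), 581--610.
\bibitem{LR} P. Lella and M. Roggero, \emph{Rational components of Hilbert schemes}, Rend. Semin. Mat. Univ. Padova 126 (2011), 11--45.
\bibitem{vN} J. von Neumann, \emph{Continuous geometry}, Princeton University Press, 1960.
\bibitem{RS} R. Ramkumar and A. Sammartano, \emph{On the tangent space to the Hilbert scheme of points in $\mathbb P^3$}, arXiv:1910.07662.
\bibitem{SS} M. Satriano and A. P. Staal, \emph{Small elementary components of Hilbert schemes of points}, arXiv:2112.01481.
\bibitem{St} V. Strassen, \emph{Relative bilinear complexity and matrix multiplication}, J. Reine Angew. Math. 375/376 (1987), 406--443.
\bibitem{Va} R. Vakil, \emph{Murphy's law in algebraic geometry: badly-behaved deformation spaces}, Invent. Math. 164 (2006), 569--590.
\end{thebibliography}

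\end{document}
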